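\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newcommand{\one}{\mathbf{1}}
\newcommand{\D}{\mathcal{D}}
\renewcommand{\O}{\mathcal{O}}

\title{On varieties of general type and the Noether inequality\\ in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that every variety $X$ of general type with $p_g>0$ has a fibration, over a base of some dimension $m$, whose fibre $F$ has bounded volume and satisfies $\vol(X)/p_g(X)\ge(1-\varepsilon)\,m!\,\vol(F)/p_g(F)$.
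A refined form of this bound gives optimal Noether slopes in every dimension.
For $n$-folds that are not fibred by varieties of dimension at least $3$ and bounded volume, the optimal slope is
$(n-2)!\,(3\cdot11^n-10\cdot4^n+7)/(210(11^{n-2}+1))$, which is Kobayashi's $4/3$ when $n=3$.
For Gorenstein minimal varieties, the slopes are determined within a factor of $6$ for all dimensions of $X$ and of the fibre.
\end{abstract}

\section{Introduction}
The ground field is $\mathbb C$.

A minimal surface of general type satisfies Noether's inequality $K^2\ge2p_g-4$. The extremal surfaces with large $p_g$ are fibred by curves of genus $2$ (cf.~\cite{Ho}).
A $3$-fold of general type satisfies $\vol\ge\frac43p_g-\frac{10}3$ (cf.~\cite{CCJ} and \cite{CHJ}).
The extremal examples of Kobayashi \cite{Ko} and of Y.~Chen and Hu \cite{CH} are fibred by $(1,2)$-surfaces, that is, by surfaces with $\vol=1$ and $p_g=2$.

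The corresponding problem for $n$-folds is posed in \cite{CCJ}.
M.~Chen and Z.~Jiang \cite{CJ} proved that some inequality $\vol\ge a_np_g-b_n$ holds with $a_n>0$.
Esser, Totaro and Wang \cite{ETW} showed that $a_n\le2^{-2^{n/2}}$ for $n\ge5$, using products of a curve with a fixed variety of very small volume.

In this article we show that a small ratio $\vol/p_g$ always comes from a fibration with bounded fibres over a base of small dimension.
If bounded fibres of dimension at least $3$ are excluded, the optimal slope grows factorially with $n$, and we compute it exactly.

By a \emph{fibration} we mean a dominant rational map with irreducible general fibre. The identity and the constant map are allowed.
Invariants are computed on smooth projective models, and a point has $\vol=p_g=1$.
For $1\le k<n$, let $\mathcal X(n,k,N)$ be the class of $n$-folds of general type with $p_g>0$ that have no fibration whose general fibre has dimension $>k$ and volume $\le N$. Put
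\[
\mu(n,k)=\lim_{N\to\infty}\ \inf_{X\in\mathcal X(n,k,N)}\frac{\vol(X)}{p_g(X)} .
\]
Define $\mu_G(n,k)$ in the same way, using only those $X$ that have a Gorenstein minimal model.
Thus $\mu(n,n-1)$ is the asymptotic slope of the unrestricted Noether inequality, and the results above give $\mu(2,1)=2$ and $\mu(3,2)=\frac43$.
We begin with the examples.

\begin{thm}\label{thm:example}
Let $1\le k<n$. In each of the following cases there is a sequence of canonically polarized Gorenstein $n$-folds $X_e$ with canonical singularities, such that for every $N$ we have $X_e\in\mathcal X(n,k,N)$ when $e\gg0$, and such that $K_{X_e}^n/p_g(X_e)$ has the stated limit.
\begin{enumerate}[\upshape (a)]
\item For $k=1$, the limit is $(n-1)!\,\dfrac{3^n-1}{3^{n-1}+1}$.
\item For $k=2$, the limit is $(n-2)!\,\dfrac{3\cdot11^n-10\cdot4^n+7}{210\,(11^{n-2}+1)}$.
\item For arbitrary $k$, the limit is less than $6\,(n-k)!$.
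\end{enumerate}
\end{thm}

These varieties are hypersurfaces in weighted projective bundles over $\mathbb P^{n-k}$. For $n=3$, such a description of the Noether line is due to Coughlan and Pignatelli \cite{CP}.
Case (a) is the double cover construction of \cite{Ko} and \cite{CH} over a larger base, and its constant already occurs in examples of Hu and Zhang \cite[Section~2]{HZ}.

The lower bounds rest on the following structure theorem.
It involves birational invariants $\lambda_m(F)$, defined in Section~3.3, which take into account the singularities of the canonical divisors of $F$.

\begin{thm}\label{thm:structure}
For every $n\ge1$ and $0<\varepsilon<1$ there is a number $N$ with the following property.
Every $n$-fold $X$ of general type with $p_g(X)>0$ has a fibration, over a base of some dimension $m$, whose very general fibre $F$ satisfies
\begin{enumerate}[\upshape (a)]
\item $p_g(F)>0$ and $\vol(F)\le N$;
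\item $\dfrac{\vol(X)}{p_g(X)}\ \ge\ (1-\varepsilon)\,m!\,\lambda_m(F)\ \ge\ (1-\varepsilon)\,m!\,\dfrac{\vol(F)}{p_g(F)}$.
\end{enumerate}
\end{thm}

The closest earlier inequalities are those of T.~Zhang \cite{Zh}, Z.~Jiang \cite{Ji}, and Hu and Zhang \cite{HZ}. In those works the fibration, or a map to an abelian variety, is given in advance.
Fibrations with fibres of bounded volume appear in the study of pluricanonical maps in \cite{La}, \cite{CL} and \cite{Wa}.
Ours is constructed from multiplicities at a very general point, following ideas of \cite{EKL}, \cite{Na}, \cite{HK} and \cite{AI}.
The main step is Proposition~\ref{prop:lift}, which turns one section vanishing to high order along $F$ into many such sections.

Estimating $\lambda_m(F)$ gives our main result (see Section~4).

\begin{thm}\label{thm:noether}
The following statements hold.
\begin{enumerate}[\upshape (a)]
\item For $n\ge2$, we have $\mu(n,1)=\mu_G(n,1)=(n-1)!\,\dfrac{3^n-1}{3^{n-1}+1}$.
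\item For $n\ge3$, we have $\mu(n,2)=\mu_G(n,2)=(n-2)!\,\dfrac{3\cdot11^n-10\cdot4^n+7}{210\,(11^{n-2}+1)}$.
\item For $n\ge3$ and $\varepsilon>0$ there is $N$ such that every $X\in\mathcal X(n,2,N)$ with
\[\vol(X)\le(1-\varepsilon)(2-2^{2-n})(n-2)!\,p_g(X)\]
is fibred by $(1,2)$-surfaces. Moreover, $(2-2^{2-n})(n-2)!>\mu(n,2)$.
\item For all $1\le k<n$, we have $(n-k)!\le\mu_G(n,k)<6\,(n-k)!$ and $c_k(n-k)!\le\mu(n,k)<6\,(n-k)!$, where $c_k>0$ depends only on $k$.
\end{enumerate}
\end{thm}

For example, a $4$-fold with large $p_g$ and $\vol\le(\frac{197}{61}-\varepsilon)p_g$ has a pencil of $3$-folds of bounded volume, and $\frac{197}{61}$ is optimal.
By (d), a Gorenstein minimal $n$-fold with $K^n\le Cp_g$ and large volume has a fibration with bounded fibres over a base whose dimension $m$ satisfies $m!\le C$, whatever $n$ is.

We do not determine the exact value of $\mu(n,k)$ for $k\ge3$. In particular, we do not compute the unrestricted slope $\mu(n,n-1)$ for $n\ge4$.
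Our method would need a detailed knowledge of $k$-folds of small volume for this.

\section{Examples}
Write $m=n-k$, and let $h_m$ be the complete homogeneous symmetric polynomial of degree $m$.
Fix an integer $e>m+1$.
We use split weighted projective bundles over $\mathbb P^m$. Let $\xi$ be the tautological class and $H$ the pullback of a hyperplane.
A fibre coordinate of \emph{degree} $d$ and \emph{weight} $w$ is a section of $d\xi-weH$.
Let $X=X_e$ be one of the following hypersurfaces, where $c$ is a form on $\mathbb P^m$ with smooth zero locus, of the degree that makes the equation homogeneous.
\begin{enumerate}[\upshape (a)]
\item The coordinates $x_0,x_1,z$ have degrees $1,1,3$ and weights $3,1,4$, and
\[z^2=x_0x_1^5+c\,x_0^6 .\]
\item The coordinates $x_0,x_1,y,z$ have degrees $1,1,2,5$ and weights $11,1,8,20$, and
\[z^2=y^5+x_0^3x_1^7+c\,x_0^{10}.\]
\item The coordinates $x_0,\dots,x_k,z$ have degrees $1,\dots,1,k+2$ and weights $k+3,2,1,\dots,1,2k+4$, and
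\[z^2=x_1^{2k+4}+x_0^2\,(x_2^{2k+2}+\dots+x_k^{2k+2})+c\,x_0^{2k+4}.\]
\end{enumerate}

\begin{lem}\label{lem:example}
The $n$-fold $X$ has Gorenstein canonical singularities. The divisor $\xi-eH$ is nef on $X$, and $K_X=\xi-(m+1)H$ is ample.
\end{lem}
\begin{proof}
The hypersurface avoids the singular locus of the bundle. It is smooth where $x_0\ne0$, because $\{c=0\}$ is smooth.
Consider the points with $x_0=0$.
In (a), they are smooth.
In (b), the singular ones have local equation $z^2=y^5+x_0^3\cdot(\text{unit})$, which is the product of an $E_8$ point and a smooth germ.
In (c), the singular ones have local equation $z^2=x_1^{2k+4}+x_0^2v$, where $v$ is a unit or a further local coordinate. This is the product of a Du Val or compound Du Val point and a smooth germ.
So the singularities are canonical.

In each case the degree of the equation is one more than the sum of the degrees, and its weight is the sum of the weights. Adjunction gives the formula for $K_X$.
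The $k+1$ coordinates other than $z$ have no common zero on $X$ and satisfy $w\ge d$, so $\xi-eH$ is nef.
It is also ample over $\mathbb P^m$. Hence $K_X=(\xi-eH)+(e-m-1)H$ is ample.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $Z$ be the general fibre of a fibration of $X$, with $j=\dim Z>k$.
Its image in $\mathbb P^m$ is not a point. By Lemma~\ref{lem:example},
\[
\vol(Z)\ge K_X^j\cdot Z\ge(e-m-1)\,K_X^{j-1}\cdot H\cdot Z\ge e-m-1 .
\]
So $X_e\in\mathcal X(n,k,N)$ for $e\gg0$.

Let $q_0,\dots,q_k$ be the ratios $w/d$ of the coordinates other than $z$.
Then $\prod(\xi-q_ieH)=0$ on $X$, and $v_0=\xi^kH^m$ equals $2,1,2$ in the three cases.
Hence $\xi^{n-j}H^j=v_0\,h_{m-j}(q)\,e^{m-j}$.
The direct image of $\xi$ on $\mathbb P^m$ is $\bigoplus\O(we)$, summed over the coordinates of degree one. So $p_g(X)=\sum\binom{we-1}{m}$, and
\[
\lim_{e\to\infty}\frac{K_X^n}{p_g(X)}=m!\,\frac{v_0\,h_m(q_0,\dots,q_k)}{\sum w^m}.
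\]
Now (a) and (b) follow from
\[
2h_m(3,1)=3^{m+1}-1,\qquad 210\,h_m(11,4,1)=3\cdot11^{m+2}-10\cdot4^{m+2}+7 .
\]
In (c) we have
\[
\frac{h_m(q)}{q_0^m}\le\prod_{i\ge1}\Big(1-\frac{q_i}{q_0}\Big)^{-1}
=\Big(1+\frac2{k+1}\Big)\Big(1+\frac1{k+2}\Big)^{k-1}\le\exp(1)<3 .\qedhere
\]
\end{proof}

\begin{rem}
For $n=3$, example (b) has $K_X^3=16e-6$ and $p_g=12e-2$, so it lies on the Noether line.
For $n=4$, it has $K_X^4=197e^2-192e+54$ and $p_g=61e^2-18e+2$, so $K_X^4-\frac{197}{61}p_g\to-\infty$.
Thus the loss of $\varepsilon$ in the slope cannot be replaced by an additive constant.
\end{rem}

\section{Base loci of the pluricanonical linear systems}
This section contains the proof of Theorem~\ref{thm:structure}.
We fix an integer $\Lambda\ge6$ and put $\delta=5/\Lambda$.
Inequalities between vectors hold in every coordinate, and $\one=(1,\dots,1)$.

\subsection{Setting}
Let $X$ be a smooth projective $n$-fold of general type with $p_g(X)>0$, and put $R_l=H^0(X,lK_X)$.
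By \cite{BCHM} we may assume that $X$ maps to its canonical model. Let $P$ be the pullback of the canonical divisor of that model.
Then $P$ is nef, $P^n=\vol(X)$, and $R_l=H^0(X,lP)$ for divisible $l$.

Choose a countable algebraically closed field of definition $k_0\subset\mathbb C$.
A point is \emph{very general} if it lies on no proper subvariety defined over $k_0$. Any two such points are conjugate under $\mathrm{Aut}(\mathbb C/k_0)$.

\begin{lem}[{cf.~\cite[Proposition~2.3]{EKL}}]\label{lem:ekl}
Let $x$ be very general, let $V\ni x$ be an irreducible subvariety, and let $0\ne s\in R_l$.
Then there is $s'\in R_l$ with $s'|_V\ne0$ and $\mult_xs'\ge\mult_xs-\mult_Vs$.
\end{lem}
\begin{proof}
Spread out $(x,V,s)$ over a smooth affine $k_0$-variety $S$, so that it is the fibre at a very general point of $S$.
We obtain subvarieties $\mathcal Z\subset\mathcal V\subset X\times S$ and a section of $\mathrm{pr}_X^*(lK_X)$. Since $x$ is very general, $\mathcal V$ dominates $X$.
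In this situation the cited proposition gives a section of the same bundle that does not vanish on $\mathcal V$ and has multiplicity at least $\mult_xs-\mult_Vs$ along $\mathcal Z$.
Restrict it to a suitable very general point of $S$ and conjugate.
\end{proof}

\begin{prop}\label{prop:fibration}
There are an integer $t$, bounded in terms of $n$ and $\Lambda$, and a fibration $f\colon X\dashrightarrow Y$ over $k_0$ with the following properties. Let $F$ be the fibre through a very general point $x$, and let $m=\dim Y$.
\begin{enumerate}[\upshape (a)]
\item We have $\mult_Fs\ge\mult_xs-tl$ for all $l$ and all $0\neq s\in R_l$.
\item If $m>0$, then for some $l$ the sections $s\in R_l$ with $\mult_Fs\ge(n\cdot n!\,\Lambda+1)l$ generate an ideal of height $m$ in $\O_{X,F}$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider the closed sets
\[
B_t(x)=\{z\in X:\ \mult_zs\ge\mult_xs-tl\ \text{ for all } l\ge1 \text{ and } 0\ne s\in R_l\}.
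\]
They contain $x$ and increase with $t$. If $z\in B_t(x)$, then $B_t(z)\subset B_{2t}(x)$.
Put $t_0=1$ and $t_{j+1}=2t_j+n\cdot n!\,\Lambda$.
For some $j\le n$, the numbers $t=t_j$ and $T=t_{j+1}$ satisfy
\[\dim_xB_t(x)=\dim_xB_T(x)=:k .\]
By conjugation this holds at every very general point.

Let $Z$ be a $k$-dimensional component of $B_t(x)$ through $x$.
Let $k_1\supset k_0$ be a countable algebraically closed field over which $x$, and hence every $B_{t'}(x)$, is defined.
Take $z\in Z$ generic over $k_1$. Then $z$ is very general in $X$.
Any component $Z'$ of $B_t(z)$ through $z$ lies in a component $Z''$ of $B_T(x)$.
Since $Z''$ is defined over $k_1$ and contains $z$, it contains $Z$, and so it contains $x$.
Thus $\dim Z''\le k$ and $Z'\subset Z''=Z$.
As $\dim_zB_t(z)=k$, we conclude that $Z$ is the only component of $B_t(z)$ through $z$.

By conjugation, $B_t(x)$ has a unique component $Z(x)$ through $x$ for every very general $x$. It is defined over $k_0(x)$.
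So $x\mapsto[Z(x)]$ defines a rational map $f$ to the Chow variety of $X$. Let $Y$ be the closure of its image.
The fibre through $x$ is contained in $Z(x)$, and it contains the dense set of points $z$ considered above. Hence $F=Z(x)$, and (a) follows.

By (a), the sections with $\mult_xs>Tl$ have multiplicity greater than $(T-t)l$ along $F$.
If all of them vanish on an irreducible $V\ni x$, then $V\subset B_T(x)$ by Lemma~\ref{lem:ekl}, so $\dim V\le k$.
Finitely many of these sections, raised to suitable powers, give (b).
\end{proof}

If $m=0$, then (a) says that $\mult_xs\le tl$ for all $s\neq0$. So $\vol(X)\le t^n$, and Theorem~\ref{thm:structure} holds with $\lambda_0=\vol/p_g$.
Assume from now on that $m>0$, and put $k=n-m$.
After blowing up over $k_0$, we may assume that $Y$ is smooth and $f$ is a morphism.

Choose regular parameters $u_1,\dots,u_m$ at $y=f(x)$. They identify $K_X|_F$ with $K_F$.
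Near $y$, the sheaf $f_*\O_X(lK_X)$ is locally free with fibre $H^0(F,lK_F)$.
In a local frame, each $s\in R_l$ therefore has an expansion $\sum\sigma_\alpha u^\alpha$ with $\sigma_\alpha\in H^0(F,lK_F)$.
Order $\mathbb N^m$ first by the total degree $|\alpha|$ and then lexicographically.
The first nonzero term is the \emph{initial term} of $s$. It does not depend on the frame.
Let $W_{l,\alpha}\subset H^0(F,lK_F)$ be the vector space consisting of $0$ and all $\sigma$ such that $\sigma u^\alpha$ is an initial term. Then
\begin{equation}\label{eq:W}
\dim R_l=\sum_\alpha\dim W_{l,\alpha},\qquad W_{l,\alpha}\cdot W_{l',\alpha'}\subset W_{l+l',\alpha+\alpha'},\qquad W_{l,0}=R_l|_F .
\end{equation}

\begin{lem}\label{lem:W}
The spaces $W_{l,\alpha}$ have the following properties.
\begin{enumerate}[\upshape (a)]
\item If $\alpha\le\beta$, then $W_{l,\beta}\subset W_{l,\alpha}$.
\item There are $p\ge1$ and a nonzero $\psi\in W_{p,\Lambda p\one}$.
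\item If $p$ divides $l$, then $(l+1)^m\dim W_{l,0}\le\binom{(m+2t)l+n}{n}$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $s$ have initial term $\sigma u^\beta$, with $\beta_i>0$.
The sections of $R_l$ vanishing to order at least $|\beta|$ along $f^{-1}(y')$ form a space whose dimension is constant for $y'$ near the very general point $y$.
So $s$ extends to a holomorphic family $s_{y'}$ of such sections.
Differentiate this family at $y'=y$ in the $i$-th direction.
The result is an element of $R_l$ whose lowest homogeneous part is $-\partial/\partial u_i$ applied to that of $s$. Its initial term is $-\beta_i\sigma u^\beta/u_i$.

(b) We compare two sets of successive minima, in the spirit of \cite{AI}.
Let $b_i$ be the supremum of the numbers $b>0$ such that, for some $l$, the sections of $R_l$ with $\mult_Fs\ge bl$ generate an ideal of height at least $i$ in $\O_{X,F}$.
Then $b_1\ge\dots\ge b_m>n\cdot n!\,\Lambda$.

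Given $0<b_i'<b_i$ and a sufficiently divisible $l$, we can choose successively $D_1,\dots,D_m\in|lP|$ with $\mult_FD_i\ge b_i'l$ that meet properly at the generic point of $F$.
Intersect them one at a time, and discard at each step the components that do not contain $F$.
As $P$ is nef, discarding components does not increase the degree. Hence
\begin{equation}\label{eq:bezout}
P^n\ge b_1\cdots b_m\,(P^k\cdot F).
\end{equation}

Next put $w_i=\sup\{\alpha_i/l: W_{l,\alpha}\ne0\}$.
By (a), we have $\dim W_{l,\alpha}\le h^0(F,lP|_F)$ for divisible $l$. So \eqref{eq:W} gives
\begin{equation}\label{eq:box}
P^n\le\frac{n!}{k!}\,w_1\cdots w_m\,(P^k\cdot F).
\end{equation}
Suppose that $i$ of the numbers $w_j$ exceed $b>0$.
By (a), there are $i$ sections of some $R_l$ whose initial monomials are powers, of degree at least $bl$, of $i$ different variables.
Their lowest homogeneous parts generate an ideal of height $i$ in $\mathbb C(F)[u_1,\dots,u_m]$. So the sections generate an ideal of height $i$ in $\O_{X,F}$, and $b_i\ge b$.
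Thus the $i$-th largest of the $w_j$ is at most $b_i$.

Since $P^k\cdot F>0$, it follows from \eqref{eq:bezout} and \eqref{eq:box} that every $w_j$ is at least $b_m/n!>m\Lambda$.
So for some $l$, each $u_j^{m\Lambda l}$ is the initial monomial of an element of $R_l$. The product of these elements gives $\psi$, with $p=ml$.

(c) For $\alpha\le l\one$, the space $W_{2l,\alpha}$ contains $\psi^{l/p}W_{l,0}$.
So the sections of $R_{2l}$ with $\mult_Fs>ml$ have codimension at least $(l+1)^m\dim W_{l,0}$.
By Proposition~\ref{prop:fibration}~(a), they include all sections with $\mult_xs>(m+2t)l$.
\end{proof}

\subsection{Some lifting results}
We use the Ohsawa--Takegoshi theorem in the following form (cf.~\cite[Theorem~3.1]{Si}).
Let $M$ be a Stein manifold, let $\tau$ be a bounded holomorphic function with $d\tau\ne0$ along $M_0=\tau^{-1}(0)$, and let $L$ be a line bundle with a semipositively curved singular metric.
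Then every $L^2$ holomorphic section of $K_{M_0}+L$ extends to an $L^2$ holomorphic section of $K_M+L$.

\begin{lem}\label{lem:OT}
Let $0\ne\sigma\in W_{d,\beta}$, let $\eta\in H^0(F,lK_F)$ with $l\ge2$, and let $\gamma\in\mathbb N^m$. Assume that
\[
\int_F\frac{|\eta|^2}{|\sigma|^{2(l-1)/d}}<\infty\qquad\text{and}\qquad\gamma+\one<\frac{l-1}d\,\beta .
\]
Then $\eta\in W_{l,\gamma}$.
\end{lem}
\begin{proof}
For each vertex $\beta'$ of the box $\prod[0,\beta_i]$, choose $s_{\beta'}\in R_d$ with initial term $\sigma u^{\beta'}$.
Choose also a basis $\{r_j\}$ of $R_l$ with linearly independent initial terms.
Take a vector $w$ of positive integers such that, for each of these finitely many sections, the initial exponent is the only exponent on which $w\cdot\alpha$ is minimal.
For instance, $w_i=C^{m+1}+C^{m-i}$ works for $C\gg0$.

Let $U\ni y$ be an affine open set over which $f$ is smooth, on which $u$ is \'etale, and in which $y$ is the only zero of $u$. Put
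\[
\mathcal M=\{(x',z,\tau)\in f^{-1}(U)\times\mathbb C^m\times\mathbb C:\ u_i(f(x'))=\tau^{w_i}z_i\ \text{ for all } i\}.
\]
The map $\tau\colon\mathcal M\to\mathbb C$ is smooth. Its fibre is $f^{-1}(U)$ for $\tau\ne0$ and $F\times\mathbb C^m$ for $\tau=0$.
Let $s\in R_a$ be one of the chosen sections, with initial term $\sigma'u^\alpha$.
Then $\hat s=\tau^{-w\cdot\alpha-a|w|}s$ is a regular relative $a$-canonical form on $\mathcal M$, and it restricts to $\sigma'z^\alpha(dz)^a$ on the central fibre.

Give $L=(l-1)K_{\mathcal M/\mathbb C}$ the metric $(\sum|\hat s_{\beta'}|^2)^{-(l-1)/d}$.
On the central fibre, the squared norm of $\eta z^\gamma(dz)^l$ is
\[
\int_F\frac{|\eta|^2}{|\sigma|^{2(l-1)/d}}\cdot\prod_i\int_{\mathbb C}\frac{|z_i|^{2\gamma_i}\,|dz_i|^2}{(1+|z_i|^{2\beta_i})^{(l-1)/d}}<\infty .
\]
Let $M$ be the part $|\tau|<1$ of an affine open subset of $\mathcal M$ meeting the central fibre. We obtain an $L^2$ extension $S$ on $M$.

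For almost every $\tau\ne0$, the restriction $S_\tau$ is $L^2$ for a smooth metric on $(l-1)K_X$, because the $s_{\beta'}$ are bounded on $X$.
Hence $S_\tau$ extends to an element of $R_l$, and it is a linear combination of the $\hat r_j$ on that fibre.
The $\hat r_j$ are independent on the central fibre, and linear independence is an open condition in $\tau$.
So $\eta z^\gamma(dz)^l$ is a linear combination of their restrictions. This means that $\eta\in W_{l,\gamma}$.
\end{proof}

Let $\D$ be the set of $\mathbb Q$-divisors $D=\frac1l\dv\eta$, where $l\ge1$ and $0\ne\eta\in H^0(F,lK_F)$.
For a prime divisor $E$ on a smooth birational model of $F$, put
\[
A_D(E)=A_\eta(E)=1+\tfrac1l\ord_E\eta\ \ge\ 1 ,
\]
where $\eta$ is regarded as a pluricanonical form on that model.
The function $A_D$ depends affinely on $D$. Inequalities between such functions are meant to hold for every $E$.
Computing on a log resolution, we see that the integral in Lemma~\ref{lem:OT} converges if
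\begin{equation}\label{eq:integrable}
lA_\eta>(l-1)A_\sigma .
\end{equation}

A pair $(D,v)\in\D\times\mathbb Q_{\ge0}^m$ is \emph{attained} if $lD=\dv\eta$ for some $l$ and some $\eta\in W_{l,lv}$.
By \eqref{eq:W}, rational convex combinations of attained pairs are attained.
Put $\Psi=\frac1p\dv\psi$, so that $(\Psi,\Lambda\one)$ is attained.

The next lemma uses the induction of Siu and P\u aun (cf.~\cite{Si} and \cite{Pa}).

\begin{lem}\label{lem:start}
For every $D\in\D$ there is $D_0\in\D$ such that, for arbitrarily small rational $\zeta>0$, the pair $(D_\zeta,0)$ is attained, where
\[
D_\zeta=\frac{D+\delta\Psi+\zeta D_0}{1+\delta+\zeta}.
\]
\end{lem}
\begin{proof}
Write $lD=\dv\eta$.
Since $K_X$ is big and $F$ is very general, we can choose a very ample $H$ on $X$ and a section $g\in H^0(X,bK_X-H)$ with $g|_F\ne0$, such that $H|_F+iK_F$ is base point free for $0\le i<l$.
Let $q$ be large and divisible, and define $j$ by $jp=\delta ql$. Put
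\[
V_0=\psi^jg\,H^0(X,H)|_F,\qquad V_i=\psi^jg\,\eta^{\lfloor i/l\rfloor}H^0\big(F,H|_F+(i-l\lfloor i/l\rfloor)K_F\big)\quad(i\ge1).
\]
The elements of $V_i$ are pluricanonical forms of degree $d_i=jp+b+i$.

We claim that $V_i\subset W_{d_i,(5ql-2i)\one}$ for $0\le i\le ql$.
For $i=0$ this holds because $\Lambda jp=5ql$.
Assume it for some $i<ql$, and let $\sigma$ be the product of two general elements of $V_i$.
Then $\dv\sigma$ is twice the fixed part of $V_i$ plus a reduced normal crossing divisor.
Every $\eta'\in V_{i+1}$ is divisible by that fixed part, so $\int|\eta'|^2/|\sigma|<\infty$.
Lemma~\ref{lem:OT} gives the claim for $i+1$.

Fix $0\ne h\in H^0(F,H|_F)$. Then $\eta^q\psi^jgh\in W_{d_{ql},0}$.
Take $D_0=\frac1b\dv(gh)$ and $\zeta=b/(ql)$.
\end{proof}

We now keep the form on $F$ fixed and raise the exponent step by step. A similar iteration underlies the $L^{2/l}$ extension theorem of \cite{BP}.

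\begin{prop}\label{prop:lift}
Let $(D',v)$ be attained, and let $D\in\D$ satisfy $A_D\ge cA_{D'}$ for a rational $c\in[0,1]$.
Let $\zeta$ be as in Lemma~\ref{lem:start}, with $\kappa:=1+\delta+\zeta<2$.
Then $(D_\zeta,(cv+\one)/\kappa)$ is attained.
\end{prop}
\begin{proof}
Since $\delta\Lambda=5$, the pair
\[
(D'',v'')=\frac1{c+\delta}\,(cD'+\delta\Psi,\ cv+5\cdot\one)
\]
is attained. Define $b>0$ by $b/(1+b)=(c+\delta)/\kappa$, and put $v^*=(cv+5\cdot\one)/\kappa$.
We have $\kappa A_{D_\zeta}>A_D+\delta A_\Psi\ge(c+\delta)A_{D''}$. Therefore
\begin{equation}\label{eq:key}
(1+b)A_{D_\zeta}>bA_{D''}\qquad\text{and}\qquad bv''=(1+b)v^* .
\end{equation}
By Lemma~\ref{lem:start}, we can write $lD_\zeta=\dv\eta$ with $\eta\in W_{l,0}$, where $l>1+b$ and $l(cv+\one)/\kappa$ is integral.

Suppose that $\eta\in W_{l,\gamma}$ and $\gamma/l<v^*-2\cdot\one$.
The pair $(D^\flat,v^\flat)$ defined by
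\[
(l-1)(D^\flat,v^\flat)=(l-1-b)(D_\zeta,\gamma/l)+b\,(D'',v'')
\]
is attained. By \eqref{eq:key},
\[
lA_{D_\zeta}>(l-1)A_{D^\flat}\qquad\text{and}\qquad(l-1)v^\flat=\gamma+(1+b)(v^*-\gamma/l)>\gamma+2\cdot\one .
\]
So $\eta\in W_{l,\gamma+\one}$ by Lemma~\ref{lem:OT} and \eqref{eq:integrable}.

It follows that $\eta\in W_{l,\gamma}$ for every $\gamma\in\mathbb N^m$ with $\gamma/l<v^*-2\cdot\one$.
Indeed, use induction on $|\gamma|$: apply the previous paragraph to the vector with entries $\max(\gamma_i-1,0)$, and then Lemma~\ref{lem:W}~(a).
Since $\kappa<2$, we may take $\gamma=l(cv+\one)/\kappa$.
\end{proof}

\subsection{Proof of Theorem 1.2}
We first define $\lambda_m(F)$ for $m\ge1$ and a $k$-fold $F$ of general type with $r=p_g(F)>0$. Put $n=m+k$.
The definition is modelled on Xiao's use of filtrations \cite{Xi} and on the concave transform of \cite{BC}.

A \emph{weight} on $H^0(F,K_F)$ consists of a complete flag $0=V_0\subset V_1\subset\dots\subset V_r$ and real numbers $a_1\ge\dots\ge a_r\ge0$ with $a_1>0$.
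We put $a(\omega)=a_i$ for $\omega\in V_i\setminus V_{i-1}$. For $D\in\D$, let
\[
G(D)=\sup\Big\{\sum t_j\,a(\omega^{(j)}):\ \sum t_j\le1,\ \ \sum t_jA_{\omega^{(j)}}\le A_D\Big\}.
\]
Here the sums are finite, the $t_j\ge0$ are rational, and $0\ne\omega^{(j)}\in H^0(F,K_F)$.
Then $G\ge0$ and $G(\dv\omega)\ge a(\omega)$. Moreover,
\begin{equation}\label{eq:G}
A_D\ge\sum t_jA_{D_j}\ \text{ and }\ \sum t_j\le1\quad\Longrightarrow\quad G(D)\ge\sum t_jG(D_j).
\end{equation}
In particular, $G$ is concave.

An ordered system of regular parameters at a point of a smooth model of $F$ defines a lexicographic valuation $\nu$ with values in $\mathbb Z^k$.
Put $\nu(\frac1l\dv\eta)=\nu(\eta)/l$.
The closure of $\nu(\D)$ is the Okounkov body of $K_F$, and its volume is $\vol(F)/k!$.
More generally, let $S$ be a graded subalgebra of the canonical ring whose semigroup of pairs $(l,\nu(\eta))$ generates $\mathbb Z^{k+1}$. Then $\dim S_l/l^k$ tends to the volume of the Okounkov body of $S$ (cf.~\cite[Proposition~2.1]{LM} and \cite{KK}).
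Define
\begin{gather*}
\varphi(\rho)=k!\,\sup_\nu\ \mathrm{Vol}\ \overline{\{\nu(D):G(D)>\rho\}},\qquad
I=\binom nk\int_0^\infty m\rho^{m-1}\varphi(\rho)\,d\rho,\\
\lambda_m(F)=\inf_{\text{weights}}\ \frac{I}{a_1^m+\dots+a_r^m}.
\end{gather*}
If $F$ is a point, then $\varphi$ is the indicator function of $[0,a_1)$, and $\lambda_m(F)=1$.

By concavity, $\varphi(\rho)\ge(1-\rho/a_1)^k\vol(F)$ for $\rho<a_1$.
So $I\ge\vol(F)\,a_1^m$, and $\lambda_m(F)\ge\vol(F)/p_g(F)$. This is the second inequality of Theorem~\ref{thm:structure}~(b).

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Choose $\Lambda$ with $(1+\delta)^{-n}\ge1-\varepsilon$, and take the fibration of Proposition~\ref{prop:fibration}.
We have $W_{1,0}\ne0$ by Lemma~\ref{lem:W}~(a), so $p_g(F)>0$.

For all $l\gg0$, the space $W_{l,0}$ defines a birational map of $F$. Hence the semigroup of $\bigoplus W_{l,0}$ generates $\mathbb Z^{k+1}$.
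By Lemma~\ref{lem:start}, its body contains $(\nu(D)+\delta\nu(\Psi))/(1+\delta)$ for all $D\in\D$.
Lemma~\ref{lem:W}~(c) then gives $\vol(F)\le2^n(n+2t)^n$. This proves (a).

For (b), fix a unit vector $\theta\in\mathbb R_{>0}^m$.
The spaces $W_{1,\lfloor\rho\theta\rfloor}$ decrease with $\rho\geq0$. They define a weight by
\[a(\omega)=\sup\{\rho:\omega\in W_{1,\lfloor\rho\theta\rfloor}\},\]
with $a(\omega)=0$ if $\omega\notin W_{1,0}$.
Write $a_i(\theta)$, $G_\theta$, $\varphi_\theta$ and $I_\theta$ for the associated data. In polar coordinates, \eqref{eq:W} becomes
\begin{equation}\label{eq:pg}
p_g(X)=\int_{\mathbb R_{>0}^m}\dim W_{1,\lfloor v\rfloor}\,dv=\frac1m\int\sum_ia_i(\theta)^m\,d\theta .
\end{equation}

For $v\in\mathbb R_{>0}^m$, consider the graded algebra $S^v=\bigoplus_lW_{l,\lceil lv\rceil}$, and put $\Theta(v)=\liminf_l k!\dim S^v_l/l^k$. We claim that
\begin{equation}\label{eq:slice}
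\Theta(v)\ge(1+\delta)^{-k}\varphi_\theta(\rho)\qquad\text{for }v=\rho\theta/(1+\delta),\quad\rho>0 .
\end{equation}
Let $G_\theta(D)>\rho$. Choose $t_j$ and $\omega^{(j)}$ as in the definition of $G_\theta$, and numbers $0\le\rho_j<a(\omega^{(j)})$, such that $\sum t_j\rho_j\ge\rho$.
The pairs $(\dv\omega^{(j)},\lfloor\rho_j\theta\rfloor)$ are attained.
Put $c=\sum t_j$, and let $(D',v')$ be their convex combination with coefficients $t_j/c$.
Then $A_D\ge cA_{D'}$ and $cv'+\one>\rho\theta$.
By Proposition~\ref{prop:lift}, for arbitrarily small $\zeta$ there is an attained pair $(D_\zeta,v_\zeta)$ with $v_\zeta>v$.
Hence the body of $S^v$ contains $(\nu(D)+\delta\nu(\Psi))/(1+\delta)$.

Since $v_\zeta>v$, any element of any $W_{l,0}$ lies in $S^v$ after multiplication by a sufficiently high power of a form attaining $(D_\zeta,v_\zeta)$.
So the semigroup of $S^v$ generates $\mathbb Z^{k+1}$ as soon as one such $D$ exists. This proves \eqref{eq:slice}.

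By \eqref{eq:W}, we have $\dim R_l\ge l^m\int\dim S_l^v\,dv$. Fatou's lemma and \eqref{eq:slice} give
\[
\vol(X)\ge\frac{n!}{k!}\int\Theta(v)\,dv\ge\frac{m!}{(1+\delta)^n}\cdot\frac1m\int\lambda_m(F)\sum_ia_i(\theta)^m\,d\theta ,
\]
where we used $I_\theta\ge\lambda_m(F)\sum a_i(\theta)^m$ on each ray. Now (b) follows from \eqref{eq:pg}.
\end{proof}

\section{Noether inequalities}
In this section we estimate $\lambda_m(F)$ for $m\geq1$ and deduce Theorem~\ref{thm:noether}.
Fix a weight on $H^0(F,K_F)$, and choose $\omega_i\in V_i\setminus V_{i-1}$.
On a suitable model of $F$, write $K_F=M_i+Z_i$, where $Z_i$ is the fixed part of $V_i$ and the moving part is base point free.

Given $\nu$, we say that a point of $\mathbb R^k$ has \emph{height} at least $c$ if it is a limit of points $\nu(D_j)$ with $\liminf G(D_j)\ge c$.
The height is a concave nonnegative function on the Okounkov body, and $I$ is at least $n!/m!$ times the integral of its $m$-th power.
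The \emph{normalized volume} of a subset of $\mathbb R^k$ is $k!$ times its volume.

\begin{lem}\label{lem:tools}
The following statements hold.
\begin{enumerate}[\upshape (a)]
\item A simplex of normalized volume $v$, whose vertices have heights at least $c_0,\dots,c_k\geq0$, contributes at least $v\,h_m(c_0,\dots,c_k)$ to this lower bound for $I$.
\item If $D-Z_i$ is effective and $\mathbb Q$-linearly equivalent to $M_i$, then $G(D)\ge a_i$. In particular, $\varphi(\rho)\ge M_i^k$ for $\rho<a_i$.
\item If $q(a,b)$ is a symmetric form of degree $m$ with nonnegative coefficients, then $q(1,b)/(1+b^m)$ is nondecreasing for $0<b\le1$.
\end{enumerate}
\end{lem}
\begin{proof}
The mean of the $m$-th power of an affine function over a simplex is $h_m(c_0,\dots,c_k)/\binom nk$, where the $c_i$ are its values at the vertices. This gives (a).

For (b), take $j$ general elements of $V_i$. Their moving parts form a reduced normal crossing divisor.
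The order of that divisor along any $E$ is at most the log discrepancy of $E$ over the chosen model, and hence at most $A_D(E)$.
So the sum of the functions $A_\omega$ of these $j$ forms is at most $(j+1)A_D$. Thus $G(D)\ge ja_i/(j+1)$ for all $j$.

For (c), put $b=\exp(-2x)$. Then $(b^i+b^{m-i})/(1+b^m)=\cosh((m-2i)x)/\cosh(mx)$, which is nonincreasing for $x\ge0$.
\end{proof}

\begin{prop}\label{prop:gorenstein}
Suppose that $K_F$ is the sum of a nef and big Cartier divisor $L$ and an effective divisor. Then $\lambda_m(F)\ge1$.
\end{prop}
\begin{proof}
Let $d$ be the dimension of the canonical image of $F$.
At a very general point, choose parameters of which the first $d$ are ratios of canonical forms. These $d$ parameters locally cut out a component $\Phi$ of a fibre of the canonical map.
We may choose the $\omega_i$ so that the $\nu(\omega_i)$ are distinct. They lie in $\mathbb Z^d\times\{0\}$, and their convex hull $Q$ has dimension $d$.

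Triangulate $Q$ using all these points as vertices, and let $g$ be the piecewise affine function with $g(\nu(\omega_i))=a_i$.
Each simplex has normalized $d$-dimensional volume at least $1$, and $h_m(c_0,\dots,c_d)\ge\sum c_j^m$. Therefore
\[
\frac{(m+d)!}{m!}\int_Qg^m\ge\sum a_i^m .
\]

The Okounkov body also contains $\{0\}\times\Delta$, where $\Delta\ni0$ is the body of the restriction of the section ring of $L$ to $\Phi$.
Since $L$ is nef and big and $\Phi$ is very general, $\Delta$ has normalized volume $L^{k-d}\cdot\Phi\ge1$ (cf.~\cite[Corollary~2.17]{ELMNP}).
For $z\in\Delta$, put $\tau(z)=\inf\{\tau>0:z\in\tau\Delta\}$.
For $q\in Q$, the point $((1-\tau(z))q,z)$ has height at least $(1-\tau(z))g(q)$. Hence
\[
I\ge\frac{n!}{m!}\int_\Delta(1-\tau)^{m+d}\int_Qg^m=(L^{k-d}\cdot\Phi)\,\frac{(m+d)!}{m!}\int_Qg^m\ge\sum a_i^m .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:curve}
If $F$ is a curve, then $\lambda_m(F)\ge(3^{m+1}-1)/(3^m+1)$.
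\end{prop}
\begin{proof}
Here $r$ is the genus. Let $\nu$ be the order of vanishing at a general point.
Clifford's theorem gives $\deg M_i\ge2i-2$. So the point $2i-2$ has height at least $a_i$, by Lemma~\ref{lem:tools}~(b).

We also have $A_{\omega_1}\le2r-1$, so $G\ge a_1/(2r-1)$ everywhere.
By concavity on $[0,2r-2]$, the point $2$ has height at least $a_1(2r-3)/(2r-1)\ge a_1/3$.
Put $b=\max(a_2,a_1/3)$. By Lemma~\ref{lem:tools}~(a) and (c),
\[
I\ge2h_m(a_1,b)+2\sum_{i\ge3}h_m(a_{i-1},a_i)\ge\frac{2h_m(3,1)}{3^m+1}(a_1^m+b^m)+4\sum_{i\ge3}a_i^m .
\]
The first coefficient equals $(3^{m+1}-1)/(3^m+1)$, which is less than $4$.
\end{proof}

\begin{prop}\label{prop:surface}
Let $F$ be a surface of general type with $p_g(F)>0$.
\begin{enumerate}[\upshape (a)]
\item If $\vol(F)\ge2$, then $\lambda_m(F)\ge2$.
\item If $\vol(F)=p_g(F)=1$, then $\lambda_m(F)\ge2-2^{-m}$.
\item If $F$ is a $(1,2)$-surface, then $\lambda_m(F)\ge h_m(11,4,1)/(11^m+1)$.
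\end{enumerate}
\end{prop}
By Noether's inequality there are no other cases.
\begin{proof}
(a) If $r=1$, use $\lambda_m(F)\ge\vol(F)$.
Assume that $r\ge2$. Let $j\ge2$ be the largest index such that $V_j$ is composed with a pencil, and let $C$ be a general member of this pencil.

If $j<r$, put $M=M_{j+1}$ and $b=a_{j+1}$. Then $M\cdot C\ge2$, because $C$ is not rational and is not contracted by $|M|$.
If $j=r$, let $M$ be the pullback of the canonical divisor of the minimal model, and put $b=0$. Again $M\cdot C\ge2$.
Otherwise the image of $C$ on the minimal model would have canonical degree $1$ and odd, hence positive, self-intersection. The Hodge index theorem would then give $\vol(F)=1$.

Define $\nu$ at a general point of $C$, with the equation of $C$ as first parameter.
For $i\le j$, the vanishing orders of $V_i$ along $C$ are $0,\dots,i-1$. So $(i-1,0)$ has height at least $a_i$.
The Okounkov body of the nef and big divisor $M$ contains $\{0\}\times[0,M\cdot C]$. So $(0,2)$ has height at least $b$.
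For $1\le i<j$, consider the triangle with vertices $(i-1,0)$, $(i,0)$ and $(0,2)$. Each of these has normalized area $2$, and their total is $2j-2$.

For $i>j$, the system $V_i$ is generically finite, so $M_i^2\ge2i-4$.
Indeed, either it has degree at least $2$ onto a surface of degree at least $i-2$, or its image is a non-ruled surface in $\mathbb P^{i-1}$, which has degree at least $2i-4$ (cf.~\cite[Section~1]{Be}).
By Lemma~\ref{lem:tools}~(b), we get $\varphi(\rho)\ge(2j-2)+2(i-j-1)$ for $\rho<a_i$. Therefore
\[
I\ge2\sum_{i<j}h_m(a_i,a_{i+1},b)+2\sum_{i\ge j+2}a_i^m\ge2\sum_ia_i^m .
\]

(b) Let $S$ be the canonical model, and let $C=\dv\omega_1$ on $S$.
Since $K_S\cdot C=1$, the curve $C$ is integral and Gorenstein, of arithmetic genus $2$, and $\omega_C=\O_C(2K_S)$.
Also $q(S)=0$, because $K_S^2=1$ (cf.~\cite{Bo}).

We claim that $C$ is not a rational curve with exactly one singular point and one branch there.
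Otherwise $\mathrm{Pic}^0(C)$ is unipotent, hence torsion free.
The base point free pencil $|\omega_C|$ has two ramification points on the normalization. At least one of them is a smooth point $w$ of $C$, and $\omega_C\cong\O_C(2w)$.
Hence $\O_C(K_S)\cong\O_C(w)$. Its section lifts to $S$, which contradicts $p_g=1$.

Take a log resolution of $(S,C)$ near $C$, with the reduced preimage of $C$ as boundary, and run the log minimal model program over $S$.
We obtain a dlt pair $(S',B)$, where $B$ is the reduced preimage of $C$ and $K_{S'}+B$ is nef over $S$.
The strict transform $C'$ of $C$ is smooth. Each of its points over $\mathrm{Sing}\,C$ lies on another component of $B$.
If there are $j$ such points, then adjunction and the claim give
\[(K_{S'}+B)\cdot C'\ge2g(C')-2+j\ge0 .\]
Since $K_{S'}+B$ is linearly equivalent to an effective divisor supported on $B$, it is nef. By log abundance for surfaces \cite{Fu}, it is semiample.

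Choose a section $\vartheta$ of $l(K_{S'}+B)$ that does not vanish on $C'$.
As a rational $l$-canonical form, it has a pole of order $l$ along $C$ and no other pole on $S$. It satisfies $\ord_E\vartheta\ge-l$ for every $E$, because $(S',B)$ is log canonical.
So $\eta=\vartheta\omega_1^l$ is a regular $2l$-canonical form that does not vanish on $C$, and $A_\eta\ge\frac12A_{\omega_1}$.

Define $\nu$ at a general point of $C$, with the equation of $C$ as first parameter.
The points $(1,0)$ and $(0,0)$ have heights at least $a_1$ and $a_1/2$. The point $(0,1)$ lies in the Okounkov body, because $K_S$ is ample and $K_S\cdot C=1$.
Thus $I\ge h_m(a_1,a_1/2,0)=(2-2^{-m})a_1^m$.

(c) We may assume that $F$ is minimal.
The pencil $|K_F|$ has no fixed part and has one simple base point $o$ (cf.~\cite{Ho}). So the local equations of $\omega_1$ and $\omega_2$ are regular parameters at $o$. We use them to define $\nu$.

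Koll\'ar proved that $(F,\frac1{10}D)$ is log canonical for every $D\in\D$ (see the appendix of \cite{CCJ}).
Hence $A_{\omega_1}\le11A_{\omega_2}$.
So $(1,0)$ and $(0,1)$ have heights at least $a_1$ and $b=\max(a_2,a_1/11)$.

For an $l$-canonical form $\eta$ with $\eta(o)\ne0$, consider the Jacobian
\[
J(\eta)=\omega_1\omega_2\eta\cdot d\log\frac{\omega_1^l}{\eta}\wedge d\log\frac{\omega_2^l}{\eta}.
\]
On every model, the wedge product has at most simple poles, and they lie on $\dv(\omega_1\omega_2\eta)$.
So $J(\eta)$ is a regular $(l+3)$-canonical form, and
\[
(l+3)A_{J(\eta)}\ge A_{\omega_1}+A_{\omega_2}+lA_\eta .
\]
In the chosen parameters one sees that $J(\eta)(o)\ne0$, so we can iterate.
The $j$-th iterate has $\nu=0$. By \eqref{eq:G}, its value of $G$ is at least $j(a_1+b)/(l+3j)$.
Thus $(0,0)$ has height at least $(a_1+b)/3$. By Lemma~\ref{lem:tools}~(a) and (c),
\[
I\ge h_m\Big(a_1,b,\frac{a_1+b}3\Big)\ge\frac{h_m(11,1,4)}{11^m+1}\,(a_1^m+b^m).\qedhere
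\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noether}]
Since $\mu\le\mu_G$, all the upper bounds follow from Theorem~\ref{thm:example}.
For the lower bounds, fix $\varepsilon$, take $N$ as in Theorem~\ref{thm:structure}, and let $X\in\mathcal X(n,k,N)$.
The fibre $F$ given by that theorem has dimension at most $k$, and $\vol(X)\ge(1-\varepsilon)\,m!\,\lambda_m(F)\,p_g(X)$.

If $F$ is a point, then $m!\,\lambda_m(F)=n!$.
If $F$ is a curve, then $m!\,\lambda_m(F)\ge(n-1)!\,(3^n-1)/(3^{n-1}+1)$ by Proposition~\ref{prop:curve}.
This last number lies between $2(n-1)!$ and $n!$ for $n\ge2$. Letting $\varepsilon\to0$ proves (a).

Put $\gamma_m=h_m(11,4,1)/(11^m+1)$. Then $\gamma_1=\frac43<\frac32$, and for $m\ge2$,
\[
\gamma_m<\Big(1-\frac4{11}\Big)^{-1}\Big(1-\frac1{11}\Big)^{-1}=\frac{121}{70}<\frac74\le2-2^{-m}.
\]
Let $k=2$. By Proposition~\ref{prop:surface} and the previous paragraph, $m!\,\lambda_m(F)\ge(2-2^{2-n})(n-2)!$ unless $F$ is a $(1,2)$-surface.
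In that case $m!\,\lambda_m(F)\ge(n-2)!\,\gamma_{n-2}$.
This proves (b). Applying the same argument with $\varepsilon/2$ proves (c).

For (d), suppose first that $X$ has a Gorenstein minimal model. The pullback of its canonical divisor restricts on $F$ to a divisor $L$ as in Proposition~\ref{prop:gorenstein}.
So $m!\,\lambda_m(F)\ge m!\ge(n-k)!$.
In general, the inequality of \cite{CJ} and the positive lower bound for volumes in each dimension \cite{HM} give a constant $c_k>0$ with $\vol(F)\ge c_k\,p_g(F)$ whenever $\dim F\le k$.
So $m!\,\lambda_m(F)\ge c_k(n-k)!$.
\end{proof}

\end{document}
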